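\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lt}{\operatorname{lt}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tC}{{\tilde C}}
\newcommand{\tD}{{\tilde D}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Bi-Lipschitz classification in two variables]{Gradient canyons and the bi-Lipschitz classification of holomorphic functions of two variables}
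\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify holomorphic function germs $(\C^2,0)\to(\C,0)$, reduced or not, up to bi-Lipschitz right-equivalence. To each tangent line we attach a finite diagram, which records the relative positions of the gradient canyons and truncated expansions of the function along them. These diagrams, taken up to rescaling and coupled by a root of the initial form, are a complete invariant. We also determine which diagrams occur. It follows that bi-Lipschitz equivalent germs are subanalytically bi-Lipschitz equivalent, and that the invariance of the augmented Newton polygon, due to Migus, P\u aunescu and Tib\u ar, extends to the coefficients on its intermediate edges.
\end{abstract}

\maketitle

\section{Introduction}

Two holomorphic germs $f,g:(\C^2,0)\to(\C,0)$ are \emph{bi-Lipschitz equivalent} if $f=g\circ\varphi$ for a germ of bi-Lipschitz homeomorphism $\varphi$ of $(\C^2,0)$. Henry and Parusi\'nski \cite{HP} showed that this relation has moduli, given by the leading coefficients of $f$ along polar arcs. P\u aunescu and Tib\u ar \cite{PT} proved that $\varphi$ matches the gradient canyons \cite{KKP} of $f$ with those of $g$, and deduced discrete invariants; see also \cite{MPT}. Further moduli, obtained by comparing the expansions of $f$ along several canyons, were found by Migus, P\u aunescu and Tib\u ar \cite{MPT1} and by Nguyen \cite{Ng}. The main theorem of \cite{MPT2} states that the augmented Newton polygon of $f_x$ along a canyon of degree $>1$ is also invariant.

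All these results are necessary conditions, and the polygon is not a complete invariant \cite[Example 7.1]{MPT2}. The search for a complete list is stated as a goal in \cite{MPT1}. The answer is known for special classes, such as Lipschitz simple germs \cite{NRT} and non-homogeneous quasihomogeneous polynomials \cite{CF}. In this paper we give it for all germs of two variables.

\medskip
\noindent\textbf{Main result.}
Let $\ell$ be a line of the tangent cone of $f$, and choose linear coordinates with $\ell=\{x=0\}$. Along a Puiseux arc $x=\xi_C(y)$ in a canyon $C$ tangent to $\ell$, write
\[
f(\xi_C(y),y)=a_C\,\theta_C(y)^{h_C},\qquad \theta_C(y)=y+\text{h.o.t.}
\]
The \emph{canyon diagram} $\cD_\ell(f)$ records, for each canyon, its number of polar arcs and the monomial $a_Cy^{h_C}$. For each pair of canyons, with contact $\delta_{CD}$, it records the leading term of $\xi_C-\xi_D$ and the series $\theta_C\circ\theta_D^{-1}$ modulo $y^{\delta_{CD}}$. Definition~\ref{def:diagram} gives the details, including the case of multiple components of $f$.

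Let $e$ be the greatest common divisor of the multiplicities of the tangent lines. A \emph{root} of the initial form $f_m$ is a form $F$ with $F^e=f_m$. We write $b_\ell(F)$ for the coefficient of the monomial of $F$ of lowest degree in $x$. A \emph{rescaling} multiplies the coordinates $x,y$ by non-zero constants.

\begin{theorem}\label{main}
Let $f,g:(\C^2,0)\to(\C,0)$ be non-zero holomorphic germs, singular at $0$. Fix coordinates as above along each of their tangent lines. The following are equivalent.
\begin{enumerate}
\item[(i)] $f$ and $g$ are bi-Lipschitz equivalent.
\item[(ii)] $f=g\circ\varphi$ for a subanalytic bi-Lipschitz homeomorphism $\varphi$ which is a $C^1$ diffeomorphism outside the singular locus of $f$.
\item[(iii)] There are a multiplicity-preserving bijection $\ell\mapsto\tilde\ell$ from the tangent lines of $f$ to those of $g$, roots $F,G$ of the initial forms, and a rescaling of the coordinates along each $\tilde\ell$, such that for every $\ell$
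\[
b_\ell(F)=b_{\tilde\ell}(G)\qquad\text{and}\qquad \cD_\ell(f)\cong\cD_{\tilde\ell}(g).
\]
\end{enumerate}
\end{theorem}

Condition (iii) involves finitely many coefficients, on which rescalings act by monomials. Theorem~\ref{realisation} determines which diagrams occur, so the two theorems together describe the set of all bi-Lipschitz classes.

\medskip
\noindent\textbf{Newton polygons and earlier invariants.}
The augmented Newton polygon depends only on the integers and exponents in the diagram. Corollary~\ref{newton} recovers \cite[Theorem 4.5]{MPT2} and adds the invariance of the edge polynomials of all co-slopes strictly between $1$ and the canyon degree. The monomials $a_Cy^{h_C}$ are the invariants of \cite{HP}. When $h_C=h_D$, the second-level invariant of \cite{MPT1,Ng} is, up to a constant factor, the first non-linear term of $\theta_C\circ\theta_D^{-1}$.

The proof of (i)$\Rightarrow$(iii) is self-contained, but uses several known ideas. The comparison of gradients comes from \cite{HP,HP1}. Step~1 of Proposition~\ref{necessity} reproves the canyon correspondence of \cite{PT}, and Step~2 follows the idea of \cite{MPT1,Ng}. The reduction to polynomials of one variable in Step~3 is in the spirit of \cite{KoP,CF}. The main new points are the implication (iii)$\Rightarrow$(ii), the fact that one transversal constant governs all scales along a tangent line, the coupling of different lines by $F$, and the realisation theorem.

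\medskip
\noindent\textbf{Examples.}
Example~\ref{ex:coupling} gives inequivalent germs which have the same diagram along every tangent line. Example~\ref{ex:sharp} shows that the range of co-slopes in Corollary~\ref{newton} is optimal.

\medskip
\noindent\textbf{Organisation of the paper.}
Section~\ref{s:prelim} defines the diagrams, and Section~\ref{s:gradient} contains the estimates on the gradient. Section~\ref{s:nec} proves (i)$\Rightarrow$(iii), and Section~\ref{s:suf} proves (iii)$\Rightarrow$(ii); the implication (ii)$\Rightarrow$(i) is trivial. Section~\ref{s:real} treats realisation, and Section~\ref{s:ex} the examples.

\section{Preliminaries}\label{s:prelim}

We write $a\lesssim b$ for $a=O(b)$ near the origin, and $a\asymp b$ if also $b\lesssim a$. Let $\F$ be the field of convergent Puiseux series in $y$, and let $\lt\xi$ be the leading term of $\xi\in\F$. Series are evaluated after choosing $\log y$; at points $y_1$ with $y_1/y$ close to $1$ we use the nearby determination. \emph{Conjugation} is the automorphism $y^q\mapsto e^{2\pi iq}y^q$ of $\F$. The series $y+\text{h.o.t.}$ form a group under composition, and composing with one of them, on either side, preserves the order of a difference. We put $y^\infty=0$.

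\subsection{Gradient canyons}
Let $m=\ord f\ge2$, and let $\ell=\{x=0\}$ be a tangent line of multiplicity $n$. Put $A=b_\ell(F)^e$. Then
\begin{equation}\label{cone}
y^{-m}f(zy,y)\ \text{ is holomorphic near $(0,0)$ and equals }Az^n+O(z^{n+1})\text{ for }y=0.
\end{equation}
The definitions below and Lemma~\ref{gradient} use only \eqref{cone}. They therefore apply to any function with this property in a cone around $\ell$. By the theorems of Weierstrass and Puiseux,
\begin{equation}\label{factor}
f_x=U(x/y,y)\,y^{m-n}\prod_{j=1}^{n-1}(x-\gamma_j(y)),\qquad U(0,0)=nA,\quad \ord\gamma_j>1,
\end{equation}
with $U$ holomorphic. For $\gamma=\gamma_i$ put $h=\ord f(\gamma(y),y)\in(m,\infty]$ and
\[
\omega_\gamma(q)=m-n+\sum_j\min\{q,\ord(\gamma-\gamma_j)\},\qquad q\ge1.
\]
This function is strictly increasing and unbounded, and $\omega_\gamma(1)=m-1$. So there is a unique $d\in(1,\infty]$ with $\omega_\gamma(d)=h-1$. The \emph{canyon} of $\gamma$ is
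\[
C=\{\xi\in\F\mid\ord(\xi-\gamma)\ge d\}.
\]
It is \emph{finite} if $d<\infty$. An \emph{infinite} canyon consists of one multiple root of $f$. By Lemma~\ref{gradient} below, $d$ is the usual gradient degree. Thus the finite canyons are those of degree $>1$ in \cite{PT,MPT2}, except that we keep conjugate canyons distinct.

Integrating \eqref{factor} in $x$ gives, for a finite canyon,
\begin{equation}\label{value}
f(x,y)=f(\gamma(y),y)+O(y^{h+d-1})\qquad\text{if } x-\gamma(y)=O(y^d).
\end{equation}
Hence all the $\gamma_j$ in $C$ have the same $h=h_C$, the same $d=d_C$ and the same canyon. Two ultrametric balls which meet are nested, so distinct canyons are disjoint.

Let $k_C$ be the number of indices $j$ with $\gamma_j\in C$. Let $\xi_C\in C$ be the \emph{trunk}, that is, the sum of the terms of $\gamma$ of order $<d$, and put $v_C(y)=f(\xi_C(y),y)$. For $C\ne D$ put
\[
\lambda_{CD}=\lt(\xi_C-\xi_D),\qquad \delta_{CD}=\ord\lambda_{CD}<\min\{d_C,d_D\}.
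\]
With the conventions $\lambda_{CC}=0$ and $\delta_{CC}=d_C$ we have
\begin{equation}\label{degree}
h_C-1=m-n+\sum_Dk_D\delta_{CD}.
\end{equation}
If $C$ is finite and $u$ is bounded, \eqref{factor} gives
\begin{equation}\label{Q}
\begin{aligned}
f_x(\xi_C+uy^d,y)&=y^{h-1}\bigl(Q_C'(u)+o(1)\bigr),\\
f(\xi_C+uy^d,y)&=v_C(y)+y^{h+d-1}\bigl(Q_C(u)+o(1)\bigr).
\end{aligned}
\end{equation}
Here $Q_C$ is a polynomial of degree $k_C+1$ with $Q_C(0)=0$. The leading coefficient of $Q_C'$ is the coefficient of the monomial $nA\prod_{D\ne C}\lambda_{CD}^{k_D}$.

\subsection{The canyon diagram}
For a finite canyon write $v_C=a_C\theta_C^{h_C}$ with $\theta_C=y+\text{h.o.t.}$

\begin{definition}\label{def:diagram}
The \emph{canyon diagram} $\cD_\ell(f)$ is the set of canyons along $\ell$, with the following labels:
\begin{itemize}
\item for each $C$, the integer $k_C$ and the monomial $\lt v_C$ (which is $0$ if $C$ is infinite);
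\item for each pair $C\ne D$, the monomial $\lambda_{CD}$;
\item for each pair of finite canyons $C\ne D$, the \emph{transition series} $\tau_{CD}=\theta_C\circ\theta_D^{-1}$ modulo terms of order $\ge\delta_{CD}$.
\end{itemize}
An \emph{isomorphism} of diagrams is a bijection preserving all labels. If $n=1$ the diagram is empty.
\end{definition}

Replacing $\xi_C$ by another arc of $C$ changes $\theta_C$ by $O(y^{d_C})$, by \eqref{value}, and so changes no label. Passing from $f(x,y)$ to $f(\alpha x,cy)$ replaces $b_\ell$, $v_C$, $\lambda_{CD}$, $\tau_{CD}$ respectively by
\[
\alpha^{n/e}c^{(m-n)/e}b_\ell,\qquad v_C(cy),\qquad \lambda_{CD}(cy)/\alpha,\qquad \tau_{CD}(cy)/c .
\]

\begin{lemma}\label{basic}
\textup{(a)} An isomorphism of diagrams commutes with conjugation.

\textup{(b)} Let $w(z,y)$ be holomorphic with $w(0,0)=0$ and $w_z(0,0)=1$. Then the function $f(yw(x/y,y),y)$ satisfies \eqref{cone} with the same $A$, and its diagram is isomorphic to that of $f$.
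\end{lemma}

\begin{proof}
(a) Let $\pi$ be an automorphism of a diagram, and suppose that $\pi C\ne C$. The differences $\xi_{\pi^{j+1}C}-\xi_{\pi^jC}$ all have the same non-zero leading term. Their sum over the cycle of $C$ is zero, which is absurd. (This is the rigidity of finite sets under risometries, cf.\ \cite{Ha}.) So isomorphisms are unique. The conjugate of an isomorphism is an isomorphism, and (a) follows.

(b) The map $\xi\mapsto yw(\xi/y,y)$ permutes the series of order $>1$ and preserves leading terms of differences. It matches the roots of the $x$-derivatives of the two functions, with their multiplicities, and the values of the functions along these roots.
\end{proof}

\section{The size of the gradient and related results}\label{s:gradient}

Around each multiple tangent line fix a cone $V=\{|x|\le\varepsilon|y|\}$. We take $\varepsilon$ so small that the cones of aperture $4\varepsilon$ are disjoint outside $0$, contain no other tangent line, and satisfy \eqref{factor} with $|U|\asymp1$. Outside the cones $V$ we have $\|\nabla f(p)\|\asymp\|p\|^{m-1}$, where $\nabla f=(f_x,f_y)$. For $p=(x,y)\in V$ put
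\begin{gather*}
\rho_C(p)=|x-\xi_C(y)|+|y|^{d_C},\qquad S_f(p,r)=\sup_{\|p_1-p\|\le r}\|\nabla f(p_1)\|,\\
M_C(y,X)=|y|^{m-n}\prod_D\bigl(|X|+|y|^{\delta_{CD}}\bigr)^{k_D}.
\end{gather*}
By \eqref{degree}, $M_C(y,0)=|y|^{h_C-1}$. We call $C$ \emph{nearest} to $p$ if it minimises $|x-\xi_C(y)|$. In this case, with $X=x-\xi_C(y)$, the triangle inequality gives
\begin{equation}\label{nearest}
\rho_D(p)\asymp|X|+|y|^{\delta_{CD}}\qquad\text{for all }D.
\end{equation}

\begin{lemma}\label{gradient}
\textup{(a)} For any canyon $C$ and $p=(\xi_C(y)+X,y)\in V$,
\[
|f_x(p)|\lesssim M_C(y,X),\qquad |f_y(p)-v_C'(y)|\lesssim\bigl(|X/y|+|\xi_C'(y)|\bigr)M_C(y,X).
\]
\textup{(b)} There is $\varepsilon_1>0$ such that, for $p\in V$ and $0\le r\le\varepsilon_1|y|$,
\[
S_f(p,r)\asymp|y|^{m-n}\prod_D(\rho_D(p)+r)^{k_D}.
\]
In particular $\|\nabla f(p)\|\asymp M_C(y,X)$ if $C$ is nearest to $p$.
\end{lemma}

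\begin{proof}
(a) Put $\Pi(X,y)=f_x(\xi_C(y)+X,y)$. If $\gamma_j\in D$, both $\xi_C-\gamma_j$ and $y(\xi_C-\gamma_j)'$ are $O(y^{\delta_{CD}})$. So \eqref{factor} gives $|\Pi|+|y\,\partial_y\Pi|\lesssim M_C(y,X)$. Differentiating
\[
f(\xi_C(y)+X,y)=v_C(y)+\int_0^X\Pi(t,y)\,dt
\]
in $y$ yields $f_y+\xi_C'f_x=v_C'+O(|X/y|M_C)$.

(b) First let $r=0$, and let $C$ be nearest. The upper bound follows from (a) and \eqref{nearest}. If $|X|\ge R_0|y|^{d_C}$ for a large constant $R_0$, then $|x-\gamma_j|\asymp\rho_D(p)$ for all $D$ and $\gamma_j\in D$. Hence $|f_x|\asymp M_C$. Otherwise $M_C\asymp|y|^{h_C-1}$, and (a) gives $|f_y|\asymp|v_C'|\asymp M_C$. The same argument works in the cone of aperture $4\varepsilon$.

Now let $r>0$. On the ball of radius $r$ we have $\rho_D\lesssim\rho_D(p)+r$. Conversely, the ball contains a point $(x_1,y)$ with $|x_1-\xi_D(y)|\gtrsim r$ for all $D$, since there are fewer than $n$ canyons. At that point $\rho_D\gtrsim\rho_D(p)+r$ for all $D$.
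\end{proof}

For small $\varepsilon_2>0$, put $\rho(p)=\min\{\varepsilon_2\|p\|,\min_D\rho_D(p)\}$ in the cones $V$, and $\rho(p)=\varepsilon_2\|p\|$ elsewhere. This function is continuous and subanalytic, and its zero set is the singular locus $\Sigma$ of $f$. We have $S_f(p,\rho(p))\asymp\|\nabla f(p)\|$. By Cauchy's inequalities there is $K\ge1$ with
\begin{equation}\label{hessian}
\|D^2f\|\le K\|\nabla f(p)\|/\rho(p)\qquad\text{on }B(p,\rho(p)/2),\quad p\notin\Sigma .
\end{equation}
The next lemma is a form of the classical correction along the gradient.

\begin{lemma}\label{correction}
There is $\eta>0$ with the following property. Let $E$ be a continuous subanalytic function germ, of class $C^1$ outside $\Sigma$, such that outside $\Sigma$
\begin{equation}\label{small}
|E|\le\eta\,\rho\,\|\nabla f\|,\qquad \|dE\|\le\eta\,\|\nabla f\| .
\end{equation}
Then $f+E=f\circ\varphi_2$ for a subanalytic bi-Lipschitz homeomorphism $\varphi_2$, which is the identity on $\Sigma$ and a $C^1$ diffeomorphism outside $\Sigma$.
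\end{lemma}

\begin{proof}
Outside $\Sigma$ put $\mathbf n=\overline{\nabla f}/\|\nabla f\|$. Then $df(\mathbf n)=\|\nabla f\|$, and $\|d\mathbf n\|\lesssim1/\rho$ by \eqref{hessian}. On the disc $|t|\le\rho(p)/2K$, the derivative of the holomorphic function $t\mapsto f(p+t\mathbf n(p))$ differs from $\|\nabla f(p)\|$ by at most $\|\nabla f(p)\|/2$. So for $\eta<1/4K$ the equation
\[
f(p+t\mathbf n(p))=f(p)+E(p)
\]
has a unique solution $t(p)$ in this disc, and $|t|\le2\eta\rho$. It is subanalytic, and it is $C^1$ by the implicit function theorem. With $p_1=p+t\mathbf n$, differentiation gives
\[
df_{p_1}(\mathbf n)\,dt=dE+(df_p-df_{p_1})-t\,df_{p_1}\circ d\mathbf n=O(\eta\|\nabla f(p)\|).
\]
Hence $\|d(t\mathbf n)\|\lesssim\eta$, with a constant independent of $E$. The map $t\mathbf n$ extends continuously by $0$ to $\Sigma$, which has real codimension at least $2$. So for small $\eta$ it is $\frac12$-Lipschitz on a ball, and we take $\varphi_2=\id+t\mathbf n$.
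\end{proof}

\section{The impact of the bi-Lipschitz equivalence on the diagram}\label{s:nec}

A tilde marks objects attached to $g$. We put $p_C(y)=(\xi_C(y),y)$.

\begin{proposition}\label{necessity}
If $f=g\circ\varphi$ with $\varphi$ bi-Lipschitz, then condition \textup{(iii)} of Theorem~\ref{main} holds.
\end{proposition}

\begin{proof}
Comparing suprema on small balls shows that $\ord g=m$. As in \cite{Sa}, the maps $t^{-1}\varphi(t\,\cdot)$ and their inverses converge along some sequence $t\to0^+$. The limit $\varphi_0$ is a bi-Lipschitz homeomorphism of $\C^2$ with $f_m=g_m\circ\varphi_0$. It induces a bijection $\ell\mapsto\tilde\ell$ of tangent lines. Near a non-zero point of $\ell$ we have $|f_m|\asymp\operatorname{dist}(\cdot,\ell)^n$, so this bijection preserves multiplicities.

The norm of the gradient is the pointwise Lipschitz constant of a function. Hence
\begin{equation}\label{compare}
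\|\nabla f(p)\|\asymp\|\nabla g(\varphi(p))\|,\qquad S_f(p,r)\asymp S_g(\varphi(p),r).
\end{equation}
The second relation is used for $p$ and $\varphi(p)$ in the cones and $r=o(\|p\|)$. There, by Lemma~\ref{gradient}(b), multiplying $r$ by a constant changes $S_f$ and $S_g$ by bounded factors.

\step{Step 1: a finite canyon is sent to a finite canyon.}
Let $C$ be a finite canyon along $\ell$, with data $h,d,k$. Put $\tilde p=(\tilde x,\tilde y)=\varphi(p_C(y))$. Since $\|\nabla g(\tilde p)\|\asymp|y|^{h-1}=o(|y|^{m-1})$, the point $\tilde p$ lies in the cone around a multiple line. By connectedness this line does not depend on $y$, and passing to the limit $\varphi_0$ shows that it is $\tilde\ell$. In particular $|\tilde y|\asymp|y|$.

Fix $q\in(1,d)$ larger than all those contacts between canyons of $f$, or of $g$, which are less than $d$. By Lemma~\ref{gradient}(b) and \eqref{compare}, we have $\|\nabla g\|\gtrsim|y|^{h-1}$ on $B(\tilde p,|y|^q)$, and
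\begin{equation}\label{growth}
\prod_{\tD}\Bigl(1+\frac r{\rho_{\tD}(\tilde p)}\Bigr)^{k_{\tD}}\asymp\Bigl(1+\frac r{|y|^d}\Bigr)^k,\qquad 0\le r\le|y|^q.
\end{equation}
Let $\tC$ minimise $\rho_{\tD}(\tilde p)$, and let $s$ be the minimum. Taking $r=|y|^d$ in \eqref{growth} gives $s\gtrsim|y|^d$. Taking $r=\min\{s,|y|^q\}$ gives $s\lesssim|y|^d$.

The point $p_1=p_{\tC}(\tilde y)$ is at distance $O(s)$ from $\tilde p$. It satisfies $\rho_{\tD}(p_1)\le2\rho_{\tD}(\tilde p)$ for all $\tD$, and $\rho_{\tC}(p_1)=|\tilde y|^{d_{\tC}}\le s$. Therefore
\[
|y|^{h-1}\lesssim\|\nabla g(p_1)\|\lesssim|y|^{h-1}\bigl(|\tilde y|^{d_{\tC}}/s\bigr)^{k_{\tC}}.
\]
It follows that $|\tilde y|^{d_{\tC}}\asymp|y|^d$ and $\|\nabla g(p_1)\|\asymp|y|^{h-1}$. For small $y$ this forces $d_{\tC}=d$ and $h_{\tC}=h$. Then \eqref{growth} with $r=|y|^q$ gives $k_{\tC}=k$.

Let $\log y$ vary in a left half-plane, and choose $\log\tilde y$ continuously. The conditions $\tilde x-\xi_{\tC}(\tilde y)=O(\tilde y^{d_{\tC}})$ for distinct $\tC$ define disjoint closed sets, so $\tC$ does not depend on $y$.

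By symmetry, $\ell$ carries a finite canyon if and only if $\tilde\ell$ does. Suppose that neither does. If $f$ has $n'$ distinct roots of order $>1$, then exactly $n-n'$ of the $\gamma_j$ are roots of $f$; so $n'=1$. Both diagrams are then empty, or both consist of one infinite canyon with $k=n-1$. Once $F$ and $G$ are chosen, a rescaling matches $b_\ell$ with $b_{\tilde\ell}$. From now on we consider only lines which carry a finite canyon.

\step{Step 2: the transition series.}
For $C$ as in Step 1, the equation $f=g\circ\varphi$ and \eqref{value} give
\begin{equation}\label{equalvalues}
v_C(y)=v_{\tC}(\tilde y)+O(y^{h+d-1}).
\end{equation}
Thus $\exp(h(\log\tilde y-\log y))\to a_C/a_{\tC}$ uniformly as $|y|\to0$. By connectedness, $\log\tilde y-\log y$ has a limit. Rescale $\tilde y$ so that $\tilde y/y\to1$, and from now on take $\log\tilde y$ close to $\log y$. As $\varphi$ is Lipschitz,
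\[
\varphi(x,y)=(o(y),\,y+o(y))\qquad\text{when }x/y\to0,
\]
and then the same holds for $\varphi^{-1}$. Consequently every canyon $C$ along $\ell$ has a partner $\tC$ along $\tilde\ell$, with the same $h,d,k$, such that
\begin{equation}\label{partner}
\varphi(p_C(y))=\bigl(\xi_{\tC}(y_C)+O(y^{d_C}),\,y_C\bigr),\qquad y_C/y\to1 .
\end{equation}
For finite $C$ this is Step 1. For infinite $C$ it holds because $\varphi$ preserves the singular locus; the equality of the $k$'s follows from \eqref{compare} by letting $r\to0$. The same construction for $\varphi^{-1}$ gives an inverse map, so $C\mapsto\tC$ is a bijection.

For finite $C$, \eqref{equalvalues} now gives $a_C=a_{\tC}$ and
\[
y_C=\psi_C(y)+O(y^{d_C}),\qquad\text{where }\psi_C:=\theta_{\tC}^{-1}\circ\theta_C .
\]
The Lipschitz condition gives $y_C-y_D=O(y^{\delta_{CD}})$. Hence
\begin{equation}\label{psi}
\ord(\psi_C-\psi_D)\ge\delta_{CD}.
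\end{equation}
Composing with $\theta_{\tC}$ on the left and $\theta_D^{-1}$ on the right, we see that \eqref{psi} is equivalent to $\tau_{CD}\equiv\tau_{\tC\tD}$ modulo $y^{\delta_{CD}}$.

\step{Step 3: the transversal constant.}
Fix any canyon $C$ along $\ell$. For $y,r>0$, with $\log y$ real, define
\[
\phi_{y,r}(u)=\frac{\tilde x-\xi_{\tC}(\tilde y)}r,\qquad\text{where }(\tilde x,\tilde y)=\varphi(\xi_C(y)+ru,\,y).
\]
Call a sequence of pairs $(y,r)$ \emph{intermediate} if $y\to0$, $r/y\to0$ and $y^{d_C}/r\to0$. Along such a sequence $\phi_{y,r}(0)\to0$, and on any bounded set the maps are eventually Lipschitz with one fixed constant. Pass to a subsequence along which they converge locally uniformly to a Lipschitz map $\phi:\C\to\C$.

We may also assume that each $(\gamma_j-\xi_C)(y)/r$ has a limit $u_j\in\C\cup\{\infty\}$. Let $J=\{j\mid u_j=\infty\}$ and $\kappa=n-1-|J|$. Put
\[
N=nAy^{m-n}r^{\kappa}\prod_{j\in J}(\xi_C-\gamma_j)(y),\qquad P(u)=\int_0^u\prod_{j\notin J}(t-u_j)\,dt .
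\]
Define $\tilde J,\tilde\kappa,\tilde N,\tilde P$ in the same way from $g$, $\tC$ and the same pairs $(y,r)$. Since $\tilde y/y\to1$, \eqref{factor} gives for fixed $u$
\begin{align*}
f(\xi_C(y)+ru,y)&=v_C(y)+rN\bigl(P(u)+o(1)\bigr),\\
g(\tilde x,\tilde y)&=v_{\tC}(\tilde y)+r\tilde N\bigl(\tilde P(\phi(u))+o(1)\bigr).
\end{align*}
The left-hand sides are equal. By Lemma~\ref{gradient}(b) and \eqref{compare},
\[
|N|\asymp S_f(p_C(y),r)\asymp S_g(\varphi(p_C(y)),r)\asymp|\tilde N|.
\]
So we may assume that $N/\tilde N\to c_0\in\C^*$. For finite $C$, \eqref{equalvalues} and $\tilde y-y_C=O(r)$ give $v_{\tC}(\tilde y)-v_C(y)=O(ry^{h_C-1})$. This is $o(rN)$, because $y^{d_C}=o(r)$. For infinite $C$ both values are zero. Therefore
\[
\tilde P\circ\phi=c_0P .
\]
The continuous map $\phi$ is thus holomorphic outside a finite set, hence entire. It is Lipschitz and non-constant, and it fixes $0$. So $\phi(u)=\alpha u$ with $\alpha\ne0$. Comparing leading terms, we get $\kappa=\tilde\kappa$ and $\alpha^{\kappa+1}=c_0$.

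The powers of $r$ now cancel in $N/\tilde N$. This quotient is therefore the value at $y$ of a Puiseux series which depends only on $J$ and $\tilde J$. Hence $\alpha$ belongs to a finite set $Z$ independent of the sequence. The regions
\[
\{(y,r)\mid 0<y<1/R,\ Ry^{d_C}<r<y/R\}
\]
are connected. For large $R$, the continuous function $\phi_{y,r}(1)$ maps such a region into an arbitrarily small neighbourhood of $Z$. So there is a single $\alpha_C\in Z$ such that $\phi_{y,r}(u)\to\alpha_Cu$, locally uniformly, along every intermediate sequence.

Take $r=y^q$, where $q>1$ is smaller than all canyon degrees and than the orders of all trunks of $f$ and $g$. We obtain
\begin{equation}\label{test}
\varphi(y^q,y)=\bigl(\alpha_Cy^q+o(y^q),\,y+o(y)\bigr).
\end{equation}
Thus $\alpha_C$ does not depend on $C$. Rescale $\tilde x$ so that it equals $1$. For $D\ne C$, take $r=y^{\delta_{CD}}$ and $u=(\xi_D-\xi_C)(y)/r$. By \eqref{partner} for $D$, the convergence $\phi_{y,r}(u)-u\to0$ says that $\lambda_{\tD\tC}=\lambda_{DC}$. Together with Step 2, this shows that $C\mapsto\tC$ is an isomorphism of diagrams.

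\step{Step 4: the roots of the initial forms.}
Choose roots $F,G$. The set $\Omega=\{p\mid|f_m(p)|>\|p\|^{m+1/2}\}$ is stable under $p\mapsto tp$ for $0<t\le1$. Any path in the connected set $\{f_m\ne0\}$ can be shrunk into $\Omega$ in this way. So the intersections of $\Omega$ with balls centred at $0$ are connected.

Since $g_m(\varphi(p))=f_m(p)+O(\|p\|^{m+1})$, we have $(G\circ\varphi/F)^e\to1$ on $\Omega$. Hence $G\circ\varphi/F$ tends to an $e$-th root of unity. After multiplying $G$ by a root of unity, the limit is $1$. For $q$ close to $1$ the arc $(y^q,y)$ lies in $\Omega$, and \eqref{test} gives $b_{\tilde\ell}(G)=b_\ell(F)$ for all the lines under consideration.
\end{proof}

Suppose that $f_m(1,0)\ne0$. Following \cite{MPT2}, the \emph{augmented Newton polygon} along a polar arc $\gamma$ is obtained from the Newton polygon of $f_x(X+\gamma(Y),Y)$ by adjoining the point $(0,h-1)$. Along a tangent line $\{x=ay\}$ we use the coordinates $(x-ay,y)$, which leave $\partial_x$ unchanged. By \eqref{partner}, the bijection $C\mapsto\tC$ induces the correspondence of canyons of \cite{PT}.

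\begin{corollary}\label{newton}
Let $f=g\circ\varphi$ with $\varphi$ bi-Lipschitz and $f_m(1,0)g_m(1,0)\ne0$. Let $\gamma\in C$ and $\tilde\gamma\in\tC$ be polar arcs in corresponding finite canyons. Then their augmented Newton polygons coincide. Moreover, after one rescaling, common to all canyons along the line, the series
\[
f_x(X+\gamma(Y),Y)\qquad\text{and}\qquad g_x(X+\tilde\gamma(Y),Y)
\]
have the same initial form for the weights $(q,1)$, for every $q\in(1,d_C)$.
\end{corollary}

\begin{proof}
The minimum of $qi+j$ over the points $(i,j)$ of the augmented polygon is $(m-1)q$ for $0<q\le1$. It is $m-n+\sum_Dk_D\min\{q,\delta_{CD}\}$ for $1\le q\le d_C$, and $h_C-1$ for $q\ge d_C$. For $1<q<d_C$, \eqref{factor} shows that the initial form is that of
\[
nAY^{m-n}\prod_D\bigl(X+\lambda_{CD}(Y)\bigr)^{k_D}.
\]
All these data are preserved, by Proposition~\ref{necessity}.
\end{proof}

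\section{Construction of the bi-Lipschitz equivalence}\label{s:suf}

In this section we assume condition (iii), and we use the rescaled coordinates along the lines $\tilde\ell$. The equivalence is built from three maps. The first matches the initial forms, the second matches the canyons, and the third removes the remaining error.

\begin{lemma}\label{homogeneous}
There is a semialgebraic $C^1$ diffeomorphism $H$ of $\C^2\setminus\{0\}$, commuting with multiplication by $\C^*$, such that $G\circ H=F$ and such that, in a cone around each $\ell$,
\[
H(x,y)=\bigl(y\,w_\ell(x/y),\,y\bigr),\qquad w_\ell(z)=z+O(z^2)\text{ holomorphic}.
\]
Here the source has the coordinates along $\ell$, and the target those along $\tilde\ell$.
\end{lemma}

Being homogeneous of degree one, $H$ extends to a bi-Lipschitz homeomorphism of $\C^2$.

\begin{proof}
Number the lines $\ell_1,\dots,\ell_r$. Let $\nu_i$ be their multiplicities in $F$, so that $\gcd(\nu_i)=1$, and let $\mu=\sum\nu_i$. Along $\ell_i$ we can write
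\[
F(z,1)=b\,\zeta(z)^{\nu_i},\qquad G(z,1)=b\,\tilde\zeta(z)^{\nu_i},
\]
with the same $b$ and with $\zeta,\tilde\zeta=z+O(z^2)$. The algebraic function $w_{\ell_i}=\tilde\zeta^{-1}\circ\zeta$ defines a map $H_i$ of the required form near $\ell_i$, with $G\circ H_i=F$.

\step{Step 1: a solution up to roots of unity.}
Choose an orientation-preserving diffeomorphism of $\mathbb P^1$ which agrees near each $\ell_i$ with the map induced by $H_i$. It has degree one, so it lifts to an equivariant diffeomorphism $H'$ of $\C^2\setminus\{0\}$. Multiplying $H'$ by a smooth function $\mathbb P^1\to\C^*$, we may assume that $H'=H_i$ near $\ell_i$.

Then $F/(G\circ H')$ is a smooth function $\mathbb P^1\to\C^*$, equal to $1$ near each $\ell_i$. Let $L$ be a logarithm of it. The map $H''=\exp(L/\mu)H'$ satisfies $G\circ H''=F$, and near $\ell_i$ it equals $H_i$ times a $\mu$-th root of unity.

\step{Step 2: removing the roots of unity.}
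Let $\Gamma\subset\Z^r$ be the set of vectors $(t_i)$ for which some equivariant diffeomorphism preserves $F$ and equals $\exp(2\pi\sqrt{-1}\,t_i/\mu)\id$ near $\ell_i$, for all $i$. This is a subgroup. We show that $\Gamma=\Z^r$.

Use coordinates in which $\{y=0\}$ is not a tangent line, and put $P(z)=F(z,1)$. Given $I\subset\{1,\dots,r\}$, let $\vartheta$ be a Dehn twist of $\C$, supported away from the roots of $P$, along a Jordan curve enclosing exactly the roots indexed by $I$. The function $P/(P\circ\vartheta)$ equals $1$ outside the twisting annulus. Let $L$ be its logarithm which vanishes near infinity. By the argument principle, $L=\pm2\pi\sqrt{-1}\sum_{i\in I}\nu_i$ on the inner disc. The map
\[
(zy,y)\longmapsto\exp(L(z)/\mu)\,(\vartheta(z)y,\,y)
\]
preserves $F$. So $\Gamma$ contains $(\sum_{i\in I}\nu_i)\sum_{i\in I}\mathbf e_i$, where the $\mathbf e_i$ are the basis vectors.

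Taking $|I|=1,2$, we find $\nu_i\mathbf e_i\in\Gamma$ and $\nu_j\mathbf e_i+\nu_i\mathbf e_j\in\Gamma$ for $j\ne i$. Hence $\nu_j^2\mathbf e_i\in\Gamma$. As the $\nu_j$ are coprime, $\mathbf e_i\in\Gamma$. Composing $H''$ with a suitable diffeomorphism now gives a smooth solution $H^0$.

\step{Step 3: semialgebraicity.}
Approximate $H^0$ on the unit sphere, in the $C^1$ norm, by a real polynomial map. Average this map to make it $S^1$-equivariant, and extend it homogeneously. Patch it with the $H_i$ near the lines, using a fixed semialgebraic $C^1$ partition of unity on $\mathbb P^1$. The resulting map $H^1$ is $C^1$-close to $H^0$, and $F/(G\circ H^1)$ is $C^1$-close to $1$. Then $H=(F/(G\circ H^1))^{1/\mu}H^1$, with the root close to $1$, is as required.
\end{proof}

\begin{proposition}\label{sufficiency}
Condition \textup{(iii)} of Theorem~\ref{main} implies condition \textup{(ii)}.
\end{proposition}

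\begin{proof}
Replace $g$ by $g\circ H$. The new function is subanalytic and $C^1$ outside the origin, and
\begin{equation}\label{sameinitial}
g-f_m=O(\|p\|^{m+1}),\qquad d(g-f_m)=O(\|p\|^m).
\end{equation}
By Lemma~\ref{basic}(b), along each $\ell$ it satisfies \eqref{cone} with the same $A$ as $f$, and we have an isomorphism of diagrams $C\mapsto\tC$. By \eqref{degree}, $d_{\tC}=d_C$ and $M_{\tC}=M_C$. Choose $\varepsilon$ small enough for both functions, and let $\eta$ be given by Lemma~\ref{correction} for $f$. We shall construct a bi-Lipschitz map $T$ such that $E=g\circ T-f$ satisfies \eqref{small}.

\step{Step 1: displacements of the canyons.}
Fix a multiple line $\ell$. For finite $C$ put $\psi_C=\theta_{\tC}^{-1}\circ\theta_C$. Equality of the transition series gives \eqref{psi}. For infinite $C$, let $\psi_C$ be the arithmetic mean of the $\psi_D$ over the finite canyons $D$ which maximise $\delta_{CD}$. If there is no finite canyon, put $\psi_C=y$.

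Then \eqref{psi} holds for all $C\ne D$. Indeed, suppose that some finite canyon $D'$ has $\delta_{CD'}\ge\delta_{CD}$. Then all the finite canyons used to define $\psi_C$ and $\psi_D$ have mutual contact $\ge\delta_{CD}$. If there is no such $D'$, then $C$ and $D$ are infinite and $\psi_C=\psi_D$.

In all cases $v_{\tC}\circ\psi_C=v_C$. Put
\[
\Delta_C(y)=p_{\tC}(\psi_C(y))-p_C(y)\in\C^2 .
\]
Using \eqref{psi}, $\lambda_{CD}=\lambda_{\tC\tD}$ and $\xi_{\tC}'=o(1)$, we get
\begin{equation}\label{Delta}
\Delta_C=o(y),\qquad\Delta_C'=o(1),\qquad\Delta_C-\Delta_D=\bigl(o(y^{\delta_{CD}}),\,O(y^{\delta_{CD}})\bigr).
\end{equation}

\step{Step 2: the map $T$.}
Fix a semialgebraic $C^1$ function $\beta:[0,\infty]\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Put
\[
\beta_C=\prod_{D\ne C}\beta\Bigl(\frac{|x-\xi_C(y)|}{|x-\xi_D(y)|}\Bigr),\qquad\chi_C=\frac{\beta_C}{\sum_D\beta_D}.
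\]
The denominator is at least $1$. Let $C$ be nearest to $p$, and $X=x-\xi_C(y)$. If $D\ne C$ and $p\in\operatorname{supp}\chi_D$, then $|y|^{\delta_{CD}}\lesssim|X|$. The derivatives of all the $\chi_D$ are $O(1/|X|)$ in the $x$-direction. They are $o(1/|X|)$ in the $y$-direction, since all $\xi_D'$ are $o(1)$.

Let $R\ge1$ be a constant to be chosen. For finite $C$ put
\[
u_C=\frac{x-\xi_C(y)}{y^{d_C}},\qquad\Theta_C(u)=\beta(|u|/R)\,(Q_C-Q_{\tC})(u).
\]
Define $T_\ell$ to be the identity outside $V$, and in $V$ put
\[
T_\ell(p)=p+\beta\Bigl(\frac{4|x|}{\varepsilon|y|}\Bigr)\sum_C\chi_C(p)\Delta_C(y)+\sum_{C\text{ finite}}\Bigl(0,\ \frac{y^{d_C}\Theta_C(u_C)}{h_Ca_C}\Bigr).
\]
By Lemma~\ref{basic}(a), changing $\log y$ only permutes the terms of each sum. For the second sum, note that $y^{h+d-1}Q_C(X/y^d)$ is the weighted initial form of $f(\xi_C+X,y)-v_C$, and that $ha_Cy^{h-1}=\lt v_C'$. So $T_\ell$ is well defined. It is subanalytic and $C^1$ outside $0$, and $T_\ell(p)=p+o(\|p\|)$.

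For $C$ nearest to $p$ we have
\[
d\Bigl(\sum_D\chi_D\Delta_D\Bigr)=\sum_D\chi_D\Delta_D'\,dy+\sum_D(\Delta_D-\Delta_C)\,d\chi_D .
\]
The outer cut-off has derivative $O(1/|y|)$. The terms $y^{d_C}\Theta_C(u_C)$ have bounded derivative in $x$, and derivative $o(1)$ in $y$. So by \eqref{Delta}, for fixed $R$ and in real $2\times2$ blocks,
\begin{equation}\label{DT}
DT_\ell-I=\begin{pmatrix}o(1)&o(1)\\O(1)&o(1)\end{pmatrix}.
\end{equation}
For the norm $K_1|x|+|y|$ with $K_1$ large, $T_\ell-\id$ is therefore $\frac12$-Lipschitz near $0$. Thus $T_\ell$ is bi-Lipschitz, is a $C^1$ diffeomorphism outside $0$, and preserves $V$. Let $T$ be the composition of the $T_\ell$ over all multiple lines.

\step{Step 3: the error.}
Put $E=g\circ T-f$. We claim that, along every sequence $p\to0$ outside $\Sigma$,
\begin{equation}\label{claim}
\limsup\Bigl(\frac{|E|}{\rho\|\nabla f\|}+\frac{\|dE\|}{\|\nabla f\|}\Bigr)\le\frac{K_2}R,
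\end{equation}
where $K_2$ depends neither on $R$ nor on the sequence. By passing to subsequences, it suffices to treat the three cases below. In Cases 2 and 3 the sequence lies in a cone $V$, a fixed canyon $C$ is nearest, $X=x-\xi_C(y)$, and $T(p)=(\tilde x,\tilde y)$. We write $h,d,k$ for the data of $C$.

\medskip\noindent\textbf{Case 1.} \emph{The angles between $p$ and the multiple lines are bounded below.}
Then $\rho\asymp\|p\|$ and $\|\nabla f\|\asymp\|p\|^{m-1}$. The terms $\Theta_C$ vanish, and in the cones $d\chi_C=O(1/\|p\|)$. Hence $DT=I+o(1)$. By \eqref{sameinitial}, $E=o(\|p\|^m)$ and $dE=o(\|p\|^{m-1})$.

\medskip\noindent\textbf{Case 2.} \emph{$X/y\to0$ and $y^d/X\to0$.}
Put $M=M_C(y,X)$. Then $\|\nabla f\|\asymp M$, $\rho\asymp|X|$ and $|y|^{h-1}=o(M)$. All the terms $\Theta_D$ vanish near $p$, and \eqref{Delta} gives
\[
\tilde y=\psi_C(y)+O(X),\qquad\tilde X:=\tilde x-\xi_{\tC}(\tilde y)=X+o(X).
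\]
Number the roots so that $\gamma_j\in D$ if and only if $\tilde\gamma_j\in\tD$. For $\gamma_j\in D$ we have, uniformly in $t\in[0,1]$,
\[
t\tilde X+(\xi_{\tC}-\tilde\gamma_j)(\tilde y)=tX+(\xi_C-\gamma_j)(y)+o\bigl(|X|+|y|^{\delta_{CD}}\bigr).
\]
For $D\ne C$ this uses $\lambda_{CD}=\lambda_{\tC\tD}$, and for $D=C$ it uses $y^d=o(X)$. The units in \eqref{factor} for $f$ and $g$ both tend to $nA$. Multiplying the factors, we obtain
\begin{equation}\label{samefx}
g_x\bigl(\xi_{\tC}(\tilde y)+t\tilde X,\tilde y\bigr)=f_x\bigl(\xi_C(y)+tX,y\bigr)+o(M).
\end{equation}
Also $v_{\tC}(\tilde y)-v_C(y)=O(Xy^{h-1})=o(XM)$. Integrating \eqref{samefx} in $t$ gives $E=o(XM)$.

By Lemma~\ref{gradient}(a), $f_y(p)$ and $g_y(T(p))$ are $o(M)$. By \eqref{DT}, $d\tilde x=dx+o(1)$ and $d\tilde y=O(1)$. So \eqref{samefx} with $t=1$ gives $dE=o(M)$.

\medskip\noindent\textbf{Case 3.} \emph{$C$ is finite and $u=u_C$ is bounded.}
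Near $p$ we have $\chi_C=1$, and the terms $\Theta_D$ with $D\ne C$ vanish. So
\[
\tilde y=\psi_C(y)+\frac{y^d\Theta_C(u)}{ha_C},\qquad\tilde x=\xi_{\tC}(\psi_C(y))+uy^d=\xi_{\tC}(\tilde y)+(u+o(1))\tilde y^d .
\]
Hence $v_{\tC}(\tilde y)=v_C(y)+y^{h+d-1}(\Theta_C(u)+o(1))$. Put
\[
W=\Theta_C+Q_{\tC}-Q_C=\bigl(\beta(|u|/R)-1\bigr)(Q_C-Q_{\tC}).
\]
By \eqref{Q}, $E=y^{h+d-1}(W(u)+o(1))$. By \eqref{Q} and Lemma~\ref{gradient}(a),
\begin{align*}
df_p&=y^{h-1}\bigl(Q_C'(u)\,dx+ha_C\,dy+o(1)\bigr),\\
dg_{T(p)}&=y^{h-1}\bigl(Q_{\tC}'(u)\,d\tilde x+ha_C\,d\tilde y+o(1)\bigr).
\end{align*}
Moreover $d\tilde x=dx+o(1)$ and $ha_C\,d\tilde y=ha_C\,dy+y^d(d\Theta_C)_u(dx/y^d)+o(1)$. Therefore $\|dE\|=|y|^{h-1}(\|dW_u\|+o(1))$.

The polynomials $Q_C$ and $Q_{\tC}$ have the same leading term, so their difference has degree at most $k$. As $W$ vanishes for $|u|\le R$,
\[
|W(u)|\lesssim(1+|u|)^{k+1}/R,\qquad\|dW_u\|\lesssim(1+|u|)^k/R .
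\]
On the other hand $\rho\asymp|y|^d(1+|u|)$ and $\|\nabla f\|\asymp|y|^{h-1}(1+|u|)^k$. The constants in these four estimates depend neither on $R$ nor on the sequence. This proves \eqref{claim}.

\medskip
Take $R>K_2/\eta$. Then \eqref{small} holds near the origin, and Lemma~\ref{correction} gives $g\circ T=f\circ\varphi_2$. For the original germ $g$, the required map is $\varphi=H\circ T\circ\varphi_2^{-1}$.
\end{proof}

Propositions~\ref{necessity} and~\ref{sufficiency} prove Theorem~\ref{main}.

\section{Realisation of canyon diagrams}\label{s:real}

Fix $m\ge n\ge2$ and $A\ne0$. Consider a family of triples $(\xi_i,k_i,v_i)$, $1\le i\le s$, which is permuted by conjugation. We assume that the $\xi_i\in\F$ are distinct and of order $>1$, that $v_i\in\F$, and that the $k_i$ are positive integers with sum $n-1$. In this section $\delta_{ij}=\ord(\xi_i-\xi_j)$, so $\delta_{ii}=\infty$. Put
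\[
\Pi(x)=nAy^{m-n}\prod_l(x-\xi_l)^{k_l},\qquad\omega_{ij}=m-n+\sum_lk_l\min\{\delta_{ij},\delta_{il}\}=\omega_{ji}.
\]

\begin{definition}
The family is \emph{admissible} if $\ord v_i>m$ for all $i$ and if, for $i\ne j$,
\begin{equation}\label{admissible}
\ord v_i>\omega_{ij}+1,\qquad\ord\Bigl(v_i-v_j-\int_{\xi_j}^{\xi_i}\Pi\,dx\Bigr)>\omega_{ij}+\delta_{ij}.
\end{equation}
Its \emph{diagram} is given by the formulas of Definition~\ref{def:diagram}.
\end{definition}

\begin{theorem}\label{realisation}
\textup{(a)} For any germ and any multiple tangent line, the family $(\xi_C,k_C,v_C)$ is admissible.

\textup{(b)} Let $f_m$ be a form of degree $m$ with $f_m(1,0)\ne0$. Along each of its multiple lines $\{x=ay\}$ prescribe an admissible family, in the coordinates $(x-ay,y)$ and for the corresponding $n$ and $A$. Then some holomorphic germ with initial form $f_m$ has the diagrams of these families.
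\end{theorem}

\begin{proof}
(a) The first inequality in \eqref{admissible} says that $d_C>\delta_{CD}$. On the segment from $\xi_D$ to $\xi_C$, replace $U$ by $nA$ and each $\gamma_j$ by its trunk in \eqref{factor}. This changes $f_x$ by terms of order $>\omega_{CD}$. Integration gives the second inequality.

(b) We first treat one line. The argument is a valued version of the classical fact that critical values are local coordinates on polynomials with given critical multiplicities.

\step{Step 1: prescribing the critical values.}
Let $\cO=\C\{y^{1/N}\}$ contain all the data. Let $\fm$ be its maximal ideal and $\mathbb K$ its fraction field. In $\mathbb K^s/\mathbb K(1,\dots,1)$ consider the free $\cO$-modules of rank $s-1$
\[
\Lambda=\{\eta\mid\ord(\eta_i-\eta_j)\ge\delta_{ij}\text{ for }i\ne j\},\quad
\Lambda'=\{w\mid\ord(w_i-w_j)\ge\omega_{ij}+\delta_{ij}\text{ for }i\ne j\}.
\]
Let $\Pi_\eta$ be obtained from $\Pi$ by replacing each $\xi_l$ by $\xi_l+\eta_l$. Let $\Psi(\eta)$ be the tuple of values of a primitive of $\Pi_\eta$ at the points $\xi_i+\eta_i$. Then $\Psi$ is a polynomial map of the quotient space to itself, and $\Psi(\Lambda)\subset\Lambda'$. Since the residue field is infinite, $\Psi$ has coefficients in $\cO$ in bases of $\Lambda$ and $\Lambda'$. Its differential at $0$ is
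\[
\eta\longmapsto(B(\xi_i))_i,\qquad\text{where }B'=-\Pi\sum_l\frac{k_l\eta_l}{x-\xi_l}.
\]

We claim that this differential is injective modulo $\fm$. Suppose that $\eta\in\Lambda\setminus\fm\Lambda$ is sent into $\fm\Lambda'$. Among the pairs $i\ne j$ with $\ord(\eta_i-\eta_j)=\delta_{ij}$, choose one with $\delta=\delta_{ij}$ minimal. Normalise $\eta_i=0$ and $B(\xi_i)=0$, and substitute $x=\xi_i+uy^\delta$.

For $\delta_{il}<\delta$, the term $\eta_l/(x-\xi_l)$ has positive order, by minimality. For $\delta_{il}\ge\delta$, let $u_l$ and $t_l$ be the coefficients of $y^\delta$ in $\xi_l-\xi_i$ and in $\eta_l$. Then $t_l$ depends only on $u_l$, and $t_i=0\ne t_j$. Let $\pi(u)$ and $\bar B(u)$ be the reductions modulo $\fm$ of $y^{-\omega_{ij}}\Pi$ and $y^{-\omega_{ij}-\delta}B$. With $l$ running over the indices such that $\delta_{il}\ge\delta$,
\[
\pi=\mathrm{const}\cdot\prod_l(u-u_l)^{k_l},\qquad\bar B'=-\pi\sum_l\frac{k_lt_l}{u-u_l}.
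\]
By assumption $\bar B(u_l)=0$ for all these $l$. So $\pi$ divides $\bar B$. Since $\deg\bar B\le\deg\pi$, we get $\bar B=c\pi$ for a constant $c$. Comparing residues of $\bar B'/\pi$ gives $t_l=-c$ for all $l$, a contradiction. This proves the claim.

By the implicit function theorem, $\Psi$ maps $\fm\Lambda$ bijectively onto $\Psi(0)+\fm\Lambda'$. This set contains $(v_i)$, by \eqref{admissible}. Represent the solution $\eta$ so that $\sum\eta_i=0$; then all $\eta_i$ have order $>1$. Let $P_\ell$ be the primitive of $\Pi_\eta$ with $P_\ell(\xi_i+\eta_i)=v_i$. By uniqueness, it is invariant under conjugation.

Thus $y^{-m}P_\ell(zy,y)$ belongs to $\C\{y\}[z]$ and equals $Az^n$ for $y=0$. By the first inequality in \eqref{admissible}, the arcs $\xi_i+\eta_i$ lie in distinct canyons of $P_\ell$. So $P_\ell$ has the prescribed diagram.

\step{Step 2: all lines at once.}
For $c\in\C^m$ near $0$ put $p_c(z)=f_m(z,1)+\sum_{j<m}c_jz^j$. Let $a$ be a root of $p_0$ of multiplicity $n\ge2$. By the versality of the standard unfolding of $w^n$ \cite{AGV}, near $a$ we can write
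\[
p_c(z)=Aw^n+\sum_{j\le n-2}s_{a,j}(c)\,w^j,
\]
with $s_{a,j}$ and $w=w(z,c)$ holomorphic, $s_{a,j}(0)=0$ and $w(z,0)=(z-a)+\text{h.o.t.}$ Differentiating at $c=0$ gives
\[
\sum_j\dot c_jz^j\equiv\sum_j\dot s_{a,j}w^j\pmod{(z-a)^{n-1}}.
\]
By Hermite interpolation, the map $c\mapsto(s_{a,j}(c))_{a,j}$ is a submersion at $0$.

A translation of $z$ depending on $y$ puts each $y^{-m}P_\ell(zy,y)$ in the same normal form, with coefficients $\hat s_{a,j}(y)$ vanishing at $0$. Lift the curve $(\hat s_{a,j}(y))_{a,j}$ to a holomorphic curve $c(y)$ with $c(0)=0$. The germ $f=y^mp_{c(y)}(x/y)$ is holomorphic and has initial form $f_m$. By Lemma~\ref{basic}(b), it has the same diagram as $P_\ell$ along each $\ell$.
\end{proof}

\section{Examples}\label{s:ex}

\begin{example}
Consider the family of \cite[Example 7.1]{MPT2}, with a perturbation:
\[
f_{t,r}=x^4+x^3y^3+y^{12}+tx^2y^7+r(x,y).
\]
Here $r$ is any convergent series in the monomials $x^iy^j$ with $3i+j\ge14$. There are two canyons $C,D$, with $k_C=2$, $k_D=1$, and
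\[
\lt v_C=y^{12},\quad\lt v_D=\tfrac{229}{256}y^{12},\quad\lambda_{DC}=-\tfrac34y^3,\quad\tau_{DC}\equiv y+\tfrac{12}{229}ty^2\bmod y^3 .
\]
A rescaling $(\alpha,c)$ preserves the first three labels exactly when $c^{12}=1$ and $\alpha=c^3$. It then multiplies $b_\ell$ by a fourth root of unity and replaces $t$ by $ct$. So $f_{t,r}$ and $f_{t',r'}$ are bi-Lipschitz equivalent if and only if $t^{12}=t'^{12}$, whatever $r$ and $r'$ are. The necessity of this condition, for $r=r'=0$, is shown in \cite{MPT2}.
\end{example}

\begin{example}\label{ex:coupling}
For $\zeta^3=1$ let
\[
f_\zeta=x^3y^3+(-3xy^9+y^{12}+y^{13})+(-3\zeta x^9y+x^{12}+x^{13}).
\]
Here $e=3$, and we take $F=xy$. Along $\{x=0\}$ there are two canyons, with trunks $\pm y^3$, with $k_\pm=1$, and with
\[
\lt v_+=-y^{12},\quad\lt v_-=3y^{12},\quad\lambda_{+-}=2y^3,\quad\tau_{+-}\equiv y-\tfrac19y^2\bmod y^3 .
\]
Only the trivial rescaling preserves this diagram. Indeed, the first two labels forbid exchanging the canyons, then $\tau_{+-}$ forces $c=1$, and $\lambda_{+-}$ forces $\alpha=1$.

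Along $\{y=0\}$, in the coordinates $(\zeta y,x)$, we find the same diagram. So the two diagrams, and the two constants $A=1$, do not depend on $\zeta$. However, the two coefficients $b_\ell(F)$ are $1$ and $\zeta^{-1}$, and their ratio does not depend on the root $F$. By Theorem~\ref{main}, $f_\zeta$ is not bi-Lipschitz equivalent to $f_1$ when $\zeta\ne1$. Thus the tangent lines cannot be treated one at a time.
\end{example}

\begin{example}\label{ex:sharp}
The germs $x^3+y^5$ and $x^3+x^2y^2+y^5$ each have one canyon, with $k=2$, $d=2$ and $\lt v=y^5$. So they are equivalent. Along the polar arc $x=0$, the initial forms of their $x$-derivatives for $q=d$ are $3X^2$ and $3X^2+2XY^2$. No rescaling identifies these forms.

Similarly, the germs $x^2(x^2-y^2)(x-ty)+y^6$ with $t\ne0,\pm1$ each have one canyon, with $k=1$ and $\lt v=y^6$. They are all equivalent, since rescaling $x$ adjusts the coefficients $b_\ell$. The initial form of the $x$-derivative for $q=1$ is
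\[
X(5X^3-4tX^2Y-3XY^2+2tY^3),
\]
and its class up to rescaling varies with $t$. So Corollary~\ref{newton} extends to neither end of the interval $(1,d_C)$.
\end{example}

\section*{Glossary of notation}

\begin{description}
\item[$m$, $n$, $e$, $F$, $b_\ell$, $A$] order of $f$, multiplicity of $\ell$, gcd of the multiplicities, root of $f_m$, and leading coefficients of $F$ and $f_m$ along $\ell$.
\item[$\xi_C$, $k_C$, $d_C$] trunk, number of polar roots and degree of a canyon.
\item[$v_C=a_C\theta_C^{h_C}$, $Q_C$] value of $f$ along the trunk, and the polynomial in \eqref{Q}.
\item[$\lambda_{CD}$, $\delta_{CD}$, $\tau_{CD}$] leading term and order of $\xi_C-\xi_D$, and the transition series.
\item[$\rho_C$, $\rho$, $M_C$, $S_f$] scales and gradient bounds of Section~\ref{s:gradient}.
\end{description}

\begin{thebibliography}{MPT2}
\bibitem[AGV]{AGV} V.~I. Arnold, S.~M. Gusein-Zade, A.~N. Varchenko, \emph{Singularities of Differentiable Maps}, vol.~I, Birkh\"auser, 1985.
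\bibitem[CF]{CF} L.~C\^amara, A.~Fernandes, \emph{Bi-Lipschitz versus analytic equivalence of two variable complex quasihomogeneous function-germs}, arXiv:2503.02085.
\bibitem[Ha]{Ha} I.~Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. London Math. Soc. 109 (2014).
\bibitem[HP]{HP} J.-P. Henry, A.~Parusi\'nski, \emph{Existence of moduli for bi-Lipschitz equivalence of analytic functions}, Compositio Math. 136 (2003), 217--235.
\bibitem[HP1]{HP1} J.-P. Henry, A.~Parusi\'nski, \emph{Invariants of bi-Lipschitz equivalence of real analytic functions}, Banach Center Publ. 65 (2004).
\bibitem[KKP]{KKP} S.~Koike, T.-C. Kuo, L.~P\u aunescu, \emph{A'Campo curvature bumps and the Dirac phenomenon near a singular point}, Proc. London Math. Soc. 111 (2015).
\bibitem[KoP]{KoP} S.~Koike, A.~Parusi\'nski, \emph{Equivalence relations for two variable real analytic function germs}, arXiv:0801.2650.
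\bibitem[MPT]{MPT} P.~Migus, L.~P\u aunescu, M.~Tib\u ar, \emph{Clustering polar curves}, arXiv:2105.14578.
\bibitem[MPT1]{MPT1} P.~Migus, L.~P\u aunescu, M.~Tib\u ar, \emph{On higher Lipschitz invariants}, arXiv:2504.13671.
\bibitem[MPT2]{MPT2} P.~Migus, L.~P\u aunescu, M.~Tib\u ar, \emph{Bi-Lipschitz invariance of Newton polygons along gradient canyons}, arXiv:2601.12897.
\bibitem[Ng]{Ng} N.~Nguyen, \emph{A bi-Lipschitz invariant for analytic function germs}, arXiv:2504.17250.
\bibitem[NRT]{NRT} N.~Nguyen, M.~Ruas, S.~Trivedi, \emph{Classification of Lipschitz simple function germs}, Proc. London Math. Soc. 121 (2020), 51--82.
\bibitem[PT]{PT} L.~P\u aunescu, M.~Tib\u ar, \emph{Concentration of curvature and Lipschitz invariants of holomorphic functions of two variables}, arXiv:1711.04643.
\bibitem[Sa]{Sa} J.~E. Sampaio, \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. 22 (2016), 553--559.
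\end{thebibliography}

\end{document}
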